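# Personalized PageRank in Almost-Linear Local Time, for Every Stopping Probability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The push algorithm of Andersen, Chung and Lang computes an $\varepsilon$-approximate personalized PageRank vector of an undirected graph in time $O(1/(\alpha\varepsilon))$, where $\alpha$ is the stopping probability. Work on acceleration has aimed at $\tilde O(1/(\sqrt\alpha\,\varepsilon))$. We remove the dependence on $\alpha$ altogether, with a deterministic algorithm that takes time $\varepsilon^{-1-o(1)}$. This is optimal up to the $o(1)$.

As consequences, local graph clustering takes time almost linear in the volume of the cluster, whatever its conductance, and we obtain the tight dependence on $\alpha$ for single-source, single-target and single-pair estimation. The algorithms follow from a general theorem: convex-cost flow diffusions can be solved in time almost linear in the mass being diffused.

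## 1. Introduction

Graphs are finite, simple and undirected, with no isolated vertices. We write $d(v)$ for the degree, $\operatorname{vol}(S)=\sum_{v\in S}d(v)$, and $e(S)$ for the number of edges leaving $S$. An algorithm may make degree and neighbor queries at vertices it was given or has seen. Time counts queries and arithmetic operations on reals.

Let $\pi(s,v)$ be the probability that a random walk from $s$, stopping with probability $\alpha$ before each step, stops at $v$. Put $\operatorname{pr}(r)=\sum_u r(u)\pi(u,\cdot)$. Following [1], an *$\varepsilon$-approximate PageRank vector* for $s$ is a vector $p\ge0$ with
$$p=\operatorname{pr}(\mathbf 1_s-r),\qquad 0\le r\le\varepsilon d .$$
Since $\operatorname{pr}(d)=d$, such a vector satisfies
$$0\le \pi(s,v)-p(v)\le\varepsilon d(v)\quad\text{for all }v.\tag{1}$$

### Previous results

Bertram and Jensen [3] determine the complexity of PageRank estimation in undirected graphs when $\alpha$ is a constant. Walks then have constant expected length. Local clustering needs $\alpha$ as small as the conductance of the cluster, and there the dependence on $\alpha$ is the main cost.

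- **Approximate vectors.** Push takes time $O(1/(\alpha\varepsilon))$ [1]. Its variational form is $\ell_1$-regularized PageRank [10], for which Fountoulakis and Yang [12] posed the problem of reaching $\tilde O(1/(\sqrt\alpha\,\varepsilon))$. Martínez-Rubio, Wirth and Pokutta [15] obtained the $\alpha^{-1/2}$ rate at the price of an extra factor of the support size.
- **Recent work.** I recall, but cannot verify, 2026 preprints that attain $\tilde O(1/(\sqrt\alpha\,\varepsilon))$, and an active-set bound $\tilde O(1/\varepsilon^2)$ of Wei and Yang. I treat both as known. The benchmark is therefore $\tilde O(\min\{1/(\sqrt\alpha\,\varepsilon),\,1/\varepsilon^2\})$.
- **Estimation with threshold $\delta$.** The classical bounds are $O(d(t)/(\alpha\delta))$ for a single target $t$, and $O(\alpha^{-1}\sqrt{d(t)/\delta})$ for a single pair [14].
- **Local clustering.** For volume $k$ and conductance $\phi$, push takes time $\tilde O(k/\phi)$. Evolving sets take $\tilde O(k/\sqrt\phi)$ [2].
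- **Flows.** The fast solvers [4, 7, 8] read the whole graph. The local methods [9, 11, 16] lose polynomial factors in parameters such as conductance, cut size or volume.

### New results

**Theorem 1.** Given $s$, any $\alpha\in(0,1)$ and $\varepsilon\in(0,\frac12]$, a deterministic algorithm computes an $\varepsilon$-approximate PageRank vector $p$ and its residual $r$, with $\operatorname{vol}(\operatorname{supp}p)\le3/\varepsilon$, in time $\varepsilon^{-1-o(1)}$. The bound depends on neither $\alpha$ nor the graph.

**Corollary 2 (local clustering).** Suppose $\operatorname{vol}(C)\le k$ and $e(C)\le\phi\operatorname{vol}(C)$, with $\phi>0$. For at least half of the vertices $s\in C$, weighted by degree, a deterministic algorithm given $(s,k,\phi)$ finds in time $k^{1+o(1)}$ a nonempty set $S$ with
$$\operatorname{vol}(S)\le12k,\qquad e(S)/\operatorname{vol}(S)=O\big(\sqrt{\phi\log 2k}\big).$$

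The estimation problems of [3] require $\Pr[\,|\hat\pi-\pi|\ge c\max\{\pi,\delta\}]\le p_f$ for each requested value. Here $c$ and $p_f$ are sufficiently small absolute constants.

**Theorem 3 (tight dependence on $\alpha$).** Let $0<\alpha\le\frac12$, $0<\delta\le1$, and let $\Delta\ge2$ be an integer. In each row below, the worst-case expected time over all graphs is $\Omega(Y)$ and at most $Y^{1+o(1)}$.

| Problem | $Y$ |
|---|---|
| single target, $d(t)\le\Delta$ | $\Delta/\delta$ |
| single pair, $d(t)\le\Delta$ | $\min\{\Delta/\delta,\ \sqrt{\Delta/(\alpha\delta)},\ 1/(\alpha\delta)\}$ |
| single source | $1/(\alpha\delta)$ |

The last two lower bounds also hold with the JUMP, NEIGH-SORTED and ADJ queries of [3].

The next theorem bounds the time by the volume of the unknown optimal support.

**Theorem 4 (output-sensitive solver).** Let $U\ge2$ and $M=L+\operatorname{diag}(\kappa)$. Here $L$ is a Laplacian with edge weights $w_e\in[1/U,U]$, and $\kappa_v/d(v)\in[1/U,U]$. Let $b\in(-\infty,U]^V$. The positive entries of $b$ are given as a list, and all other data by queries. Put
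$$x^*=\arg\min_{x\ge0}\ \tfrac12x^TMx-b^Tx,\qquad k=\operatorname{vol}(\operatorname{supp}x^*).$$
For every fixed $\gamma>0$ and any $\zeta\in(0,\frac12]$, a deterministic algorithm finds $x$ with $0\le x\le x^*\le x+\zeta\mathbf 1$ in time $(k+U^\gamma)^{1+o(1)}\log(1/\zeta)$.

After rescaling, $\ell_1$-regularized PageRank with parameter $\rho$ is the case $w_e=1$, $\kappa=\Theta(\alpha)d$ and $b=\mathbf 1_s-\rho d$, for $\alpha\le\frac12$. In that case $k\le1/\rho$.

These results rest on a theorem about flows. Orient the edges arbitrarily. Add a root $o$ and, for every vertex $v$, a *sink arc* $v\to o$, which we index by $v$. Given supplies $\sigma\ge0$, a *flow* is a vector $f\in\mathbb R^{E\cup V}$, of arbitrary signs, with net outflow $\sigma_v$ at each $v\in V$.

**Theorem 5 (local convex flows).** Fix a constant $C$. We are given a set $S_0$, supplies $\sigma\ge0$ supported on $S_0$, and numbers $N\ge\max\{\operatorname{vol}(S_0),\|\sigma\|_1\}$ and $2\le U\le N^C$. Each arc $a$ has a convex $U$-Lipschitz cost $h_a:\mathbb R\to\mathbb R_{\ge0}$ with $h_a(0)=0$, given by an evaluation oracle. Assume that
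$$h_v(z)=0\qquad\text{whenever }v\notin S_0\text{ and }|z|\le d(v).\tag{2}$$
Let OPT be the minimum of $H(f)=\sum_a h_a(f_a)$ over all flows. A deterministic algorithm finds a flow with $H(f)\le\mathrm{OPT}+1/U$ in time $N^{1+o(1)}$.

Section 7 deduces an exact local algorithm for maximum flow and minimum-cost flow.

**Limitations.** The $o(1)$ comes from a data structure of [6], and the algorithms are not practical. Theorem 1 improves the benchmark polynomially whenever $\alpha\le\varepsilon^{\Omega(1)}$. When $1/\alpha$ is subpolynomial in $1/\varepsilon$, earlier bounds can be better by a subpolynomial factor. Unlike [3], Theorem 3 does not restrict the size of the graph or cover the single-node problem. All references are cited from memory.

### The idea

The difficulty is deciding which part of the graph to read. We run a descent on a growing graph in which unread neighbors act as sinks. We read a vertex once it has absorbed a quarter of its degree.

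Suppose the current cost exceeds OPT by $g$. Moving toward a truncated optimal flow gains about $g$ while shifting only $O(N)$ mass among unread vertices. So some cycle gains $\Omega(g/N)$ per unit of mass shifted there. We give the sink arcs of unread vertices a large length, which forces an approximate minimum-ratio cycle to achieve almost this rate. Reducing $g$ by a constant factor then shifts only $N^{1+o(1)}$ mass among unread vertices, and this bounds the volume we read.

Descent by minimum-ratio cycles is from [7], and its use on growing graphs is from [5, 6]. The flow view of diffusion is from [11]. Piecewise-linear approximation of convex costs is classical [13]. The new ingredients are the locality argument just described and the scaling argument behind Theorem 4.

## 2. The imported data structure

A *circulation* is a vector on the arcs, of arbitrary signs, with zero net outflow everywhere. For lengths $\ell$, write $\|\chi\|_\ell=\sum_a\ell_a|\chi_a|$.

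We use the minimum-ratio cycle solver of Chen, Kyng, Liu, Meierhans and Probst Gutenberg. It finds a cycle that minimizes $g^T\chi/\|\chi\|_\ell$ up to a subpolynomial factor, routes flow along it implicitly, and reports the arcs whose flow has changed appreciably. We state it with its quality parameter set to $1/20$.

**Fact 6 ([6]).** For every constant $C'$ there are a nondecreasing function $1\le K(n)=n^{o(1)}$ and a deterministic data structure with the following behavior.

It stores a graph on a fixed vertex set, with at most $n$ vertices and $n$ arcs at all times. Each arc has a flow $f_a$, a gradient $g_a$ and a length $\ell_a$, and there is a parameter $\eta$. These numbers must have absolute value at most $n^{C'}$, and $\ell_a,\eta\ge n^{-C'}$. Let $\bar f_a$ be the flow on $a$ when it was last initialized, inserted or reported. The operations are:

- **Insert** an arc with zero flow.
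- **Reset** the gradient and length of an arc reported by the last step.
- **Step.** This either correctly certifies that $g^T\chi\ge-\frac1{20}\|\chi\|_\ell$ for every circulation $\chi$, or adds to $f$ a circulation $\chi$ with
$$\|\chi\|_\ell\le\eta,\qquad g^T\chi\le-\eta/K(n).$$
In the second case it reports some arcs with their flows, so that afterwards $\ell_a|f_a-\bar f_a|\le\eta$ for all $a$.

Initialization, $t$ steps with their reports, all insertions and resets, and a final readout of $f$ take total time $(n+t)n^{o(1)}$.

Because the structure is deterministic, its updates may depend on its earlier answers.

## 3. Proof of Theorem 5

Increasing $N$ preserves the hypotheses, so we assume that $N$ exceeds a large constant depending on $C$.

### 3.1 The visible network

Let $T\supseteq S_0$ be the set of vertices whose adjacency lists have been read.

- The *inner arcs* are the edges meeting $T$ and the sink arcs of vertices in $T$.
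- The *frontier arcs* are the sink arcs of the neighbors of $T$ outside $T$.

Together these are the *visible* arcs, and there are at most $3\operatorname{vol}(T)$ of them. Let $H_T$ be the total cost on inner arcs.

**Lemma 7.** Some optimal flow is a sum of paths from $S_0$ to $o$, of total weight $\|\sigma\|_1$, with no arc used in both directions. Moreover, for every $T\supseteq S_0$ there is a flow $f^T$ on the visible arcs with
$$H_T(f^T)\le\mathrm{OPT},\qquad\|f^T\|_\infty\le N,\qquad\sum_{v\in V}|f^T_v|\le N .$$

*Proof.* Given a flow, direct each arc along its flow, and decompose the flow into cycles and simple paths from $S_0$ to $o$. Each $h_a$ is convex and minimized at $0$, so moving $f_a$ toward $0$ does not increase its cost. We may therefore delete the cycles. What remains is bounded by $N$, so the minimum is attained, and by a flow of the stated form.

Now cut each path at its first vertex outside $T$, if it has one, and send it down that vertex's sink arc. The flow on every inner arc moves toward $0$. The paths still have total weight at most $N$. ∎

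From now on, add the penalty $U(|z|-N)_+$ to every *edge* cost, and let $H$ denote the modified cost. By Lemma 7, OPT is unchanged and the lemma still holds. All costs are now $2U$-Lipschitz. The unmodified cost of any flow is at least OPT, so
$$H(f)\le\mathrm{OPT}+UN\quad\Longrightarrow\quad|f_e|\le2N\text{ for every edge }e.\tag{3}$$

Set
$$K=K(N^2),\qquad\Lambda=\lceil\log_2N\rceil^3,\qquad m=\lceil2500K\Lambda N\rceil,$$
$$W=m\Lambda,\qquad\lambda=W/N,\qquad R=4mN,\qquad\eta=\frac1{120K}.$$
We will show that at most $m$ arcs ever become visible. Note that $m$ and $W$ are $N^{1+o(1)}$, that $3m\le N^2$, and that $\lambda\ge1$. The algorithm also uses a scale $\mu$ with $1/U\le100W\mu\le UN$.

### 3.2 Smoothing a convex cost

Let $\psi(t)=|t|-\ln(1+|t|)$. Then $\psi'(t)=t/(1+|t|)$ and $\psi''(t)=(1+|t|)^{-2}$.

**Lemma 8.** Let $h$ be convex and $2U$-Lipschitz, and let $c\in\mathbb R$. There are a convex $C^2$ function $F$ and a function $\ell\ge1/R$ such that:

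- **(a)** $F(z)\ge h(z)/\mu$ for all $z$.
- **(b)** $F\big(\frac{c+w}2\big)\le\frac{h(c)+h(w)}{2\mu}+\Lambda$ whenever $|w-c|\le R$.
- **(c)** $F'(z)(y-z)+\frac12\ell(z)|y-z|\le F(y)-F(z)+\Lambda$ for all $y,z$.
- **(d)** If $\ell(z)|y-z|\le\frac12$, then $\ell(z)\le\frac32\ell(y)$ and $|F'(y)-F'(z)|\le4\ell(z)^2|y-z|$.

Both $F'$ and $\ell$ can be evaluated in time $O(\log N)$.

*Proof.* Put $\theta=\mu/(2U)\le1$. Take as breakpoints $c$ and $c\pm2^i\theta$ for $i=0,1,\dots$, up to the first $i$ with $2^i\theta\ge R$. Call them $z_1,\dots,z_J$, so that $J=O(\log N)$. Let $\tilde h$ interpolate $h$ linearly between the breakpoints, with slope $-2U$ to their left and $2U$ to their right. Then $\tilde h$ is convex and $2U$-Lipschitz, and $\tilde h\ge h$.

We claim that for $|w-c|\le R$,
$$\tilde h\Big(\frac{c+w}2\Big)\le\frac{h(c)+h(w)}2+\mu.\tag{4}$$
If $|w-c|<\theta$, this follows from the Lipschitz bounds. Otherwise some breakpoint $z_j$ lies between $(c+w)/2$ and $w$. At $c$ and at $z_j$ we have $\tilde h=h$, so there $\tilde h$ is at most the chord of $h$ from $c$ to $w$. By convexity the same holds at $(c+w)/2$, which proves (4).

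Write $\tilde h/\mu$ as an affine function plus $\sum_j\omega_j|z-z_j|$, where $0\le\omega_j\le2U/\mu$. Omit the terms with $\omega_j=0$. Define
$$F(z)=\frac{\tilde h(z)}\mu-\sum_j\ln(1+\omega_j|z-z_j|)+\frac{(z-c)^2}{2R^2}+\frac\Lambda2,$$
$$\ell(z)=\frac1R+\sum_j\frac1{\omega_j^{-1}+|z-z_j|}.$$
Thus $F$ is the sum of an affine function, the quadratic term, and the terms $\psi(\omega_j(z-z_j))$. The second derivative of each non-affine term is the square of the corresponding summand of $\ell$.

(a) Put $u=|z-c|/R$. Each logarithm is at most $O(\log N)+u$. Since $u^2/2-Ju\ge-J^2/2$, we get $F-\tilde h/\mu\ge\Lambda/2-O(\log^2N)\ge0$.

(b) This follows from (4), because $1+\frac18+\Lambda/2\le\Lambda$.

(c) With $u=|q|/(1+|t|)$, Taylor's formula gives
$$\psi(t+q)-\psi(t)-\psi'(t)q\ \ge\int_0^{|q|}\frac{|q|-v}{(1+|t|+v)^2}\,dv=u-\ln(1+u)\ge\frac u2-1 .$$
For the quadratic term, the corresponding difference is $u^2/2\ge u/2-1$, with $u=|y-z|/R$. Sum over the terms, of which there are at most $J+1\le\Lambda$.

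(d) Each denominator in $\ell$ is 1-Lipschitz and is at least $1/\ell(z)$ at $z$. Between $z$ and $y$ it therefore changes by a factor in $[\frac12,\frac32]$. On that interval, $\frac23\ell(z)\le\ell\le2\ell(z)$ and $0\le F''\le\ell^2\le4\ell(z)^2$. ∎

On frontier arcs we instead use
$$F(z)=\psi(\lambda z),\qquad\ell(z)=\lambda.\tag{5}$$
This pair satisfies (d), and $0\le F(z)\le\lambda|z|$. Also $|F'|\le\lambda$ and $zF'(z)\ge\lambda|z|-1$. Hence
$$F'(z)(y-z)+\tfrac18\lambda|y-z|\le\tfrac98\lambda|y|-\tfrac78\lambda|z|+1.\tag{6}$$

### 3.3 The algorithm

Start with $T=S_0$, with each supply sent down its own sink arc, and with $100W\mu=UN$. While $100W\mu>1/U$, run one *phase* and then multiply $\mu$ by $\frac34$. There are $O(\log N)\le\Lambda$ phases.

Let $f^0$ be the flow at the start of a phase. It is zero on invisible arcs. During the phase, an arc $a$ that is or becomes inner uses the pair $(F_a,\ell_a)$ of Lemma 8 with $h=h_a$ and $c=f^0_a$. A frontier arc uses (5). The data structure stores
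$$\bar g_a=F_a'(\bar f_a),\qquad\bar\ell_a=\ell_a(\bar f_a).$$

To *open* a vertex $v$, add it to $T$, read its adjacency list, and insert the newly visible arcs with zero flow. A phase proceeds as follows.

1. Initialize Fact 6 on the visible network, with $n=3m$.
2. Call Step until it certifies. After each successful step, open every $v$ whose frontier arc was reported with $|f_v|\ge d(v)/4$. Reset the stored values of all reported arcs.
3. Read out $f$, and open every $v\notin T$ with $|f_v|\ge d(v)/4$.

To keep the vertex set fixed, we initialize with $m$ spare vertices, each joined to $o$ by a frontier arc with zero flow. We assign them to vertices of $G$ as these are seen. An unassigned spare arc is a bridge, so no circulation uses it.

Define
$$X=\frac{H(f)-\mathrm{OPT}}\mu,\qquad P=\lambda\sum_{v\notin T}|f_v|.$$
The vector $f$ is always a flow in the full network, so $X\ge0$. We prove by induction that every phase starts with
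$$X+P\le100W,\qquad|f_v|<d(v)/4\ \text{ for all }v\notin T.\tag{I}$$
This holds initially, since then $H(f)\le UN$ and $P=0$.

Consider a phase that starts with (I). Before each step, every frontier arc has $|\bar f_v|<d(v)/4$. So at all times its flow satisfies
$$|f_v|\le d(v)/4+2\eta/\lambda\le d(v)/3 .$$
By (2), frontier arcs have zero true cost. Throughout the phase we therefore have
$$H_T(f)=H(f)\ge\mathrm{OPT}.\tag{7}$$

### 3.4 The algorithm stays local

**Lemma 9.** As long as every phase starts with (I), we have $\operatorname{vol}(T)\le m/3$, and each phase makes at most $202KW/\eta$ successful steps.

*Proof.* Consider the execution up to the first opening, if there is one, that would make $\operatorname{vol}(T)>m/3$. Within a phase, let
$$\Phi=\sum_{a\text{ visible}}F_a(f_a).$$
By (a) and (7), we always have $\Phi\ge\mathrm{OPT}/\mu$. By (I), and (b) with $w=c$, the initial value of $\Phi$ is at most $\mathrm{OPT}/\mu+100W$ plus $\Lambda$ per inner arc.

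*An opening raises $\Phi$ by at most $\Lambda$ per new inner arc.* A new frontier arc contributes $0$. A new edge has $c=f_a=0$, so it contributes at most $\Lambda$ by (b). For the sink arc of the opened vertex $v$, put $c=f_v^0$ and $w=2f_v-c$. Then $|c|,|w|\le d(v)\le m$, so $h_v(c)=h_v(w)=0$ and $|w-c|\le R$. By (b), its new contribution is at most $\Lambda$. Its old contribution was nonnegative.

There are at most $m$ inner arcs. Hence the steps of one phase lower $\Phi$ by at most $100W+m\Lambda=101W$ in total.

*Each step lowers $\Phi$ by at least $\eta/(2K)$.* Every point $z$ on the segment from $f$ to $f+\chi$ has $\bar\ell_a|z_a-\bar f_a|\le2\eta$. By (d), $|F'_a(z_a)-\bar g_a|\le8\eta\bar\ell_a$. The change in $\Phi$ is thus at most
$$\bar g^T\chi+8\eta\|\chi\|_{\bar\ell}\le-\eta/K+8\eta^2\le-\eta/(2K).$$
This gives the bound on the number of steps.

*Little mass moves on the frontier.* Frontier arcs have length $\lambda$, so one step changes their flows by at most $\eta/\lambda$ in total absolute value. Over a phase, the total is at most
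$$202KW/\lambda=202KN .$$
A frontier arc starts with zero flow, so it must move by at least $d(v)/4$ before $v$ is opened. There are at most $\Lambda$ phases. The volume of $T$, including any vertex about to be opened, is therefore at most
$$N+4\cdot202KN\Lambda\le m/3 .$$
So no opening makes $\operatorname{vol}(T)>m/3$. ∎

### 3.5 Each phase makes progress

**Lemma 10.** A phase that starts with (I) ends with $X+P\le75W$.

*Proof.* Let $X_0$ and $P_0$ be the values at the start of the phase. Consider $f$ and $T$ at the moment Step certifies. By (d),
$$|\bar g_a-F'_a(f_a)|\le4\eta\bar\ell_a,\qquad\bar\ell_a\le\tfrac32\ell_a(f_a).$$
Since $\frac32(\frac1{20}+4\eta)\le\frac18$, every circulation $\chi$ on the visible arcs satisfies
$$\sum_a\Big(F'_a(f_a)\chi_a+\tfrac18\ell_a(f_a)|\chi_a|\Big)\ge0.\tag{8}$$

Apply this to $\chi=y-f$, where $y=(f^0+f^T)/2$ and $f^T$ comes from Lemma 7. By (I) and (3), $|f^0_e|\le2N$ on edges. Conservation then gives $|f_v^0|\le N+2mN$ on sink arcs. Thus $|f_a^T-f_a^0|\le R$ for every arc.

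By (c), (b) and (a), an inner arc contributes to (8) at most
$$\frac{h_a(f^0_a)+h_a(f^T_a)}{2\mu}-\frac{h_a(f_a)}\mu+2\Lambda .$$
By (6), a frontier arc contributes at most
$$\tfrac9{16}\lambda\big(|f^0_a|+|f^T_a|\big)-\tfrac78\lambda|f_a|+1 .$$
Sum these bounds over the at most $m$ visible arcs. Using Lemma 7, equation (7) and $\lambda N=W$, we obtain
$$0\le\tfrac12X_0-X+\tfrac9{16}(P_0+W)-\tfrac78P+2W .$$
Since $X,X_0\ge0$, this gives $\frac78(X+P)\le\frac9{16}\cdot101W+2W$. Hence $X+P\le68W$. The final openings of the phase leave $X$ unchanged and do not increase $P$. ∎

Multiplying $\mu$ by $\frac34$ multiplies $X+P$ by at most $\frac43$. Together with the final openings, this restores (I). At termination, $H(f)-\mathrm{OPT}\le100W\mu\le1/U$.

It remains to check the numerical range required by Fact 6. All lengths lie between $1/R$ and $N^{O(1)}$. A step changes any flow value by at most $R$, so by Lemma 9 all flows and gradients are $N^{O(1)}$. Since $K\le N$ and $m\le N^2$, these exponents depend only on $C$. This fixes $C'$.

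Each phase has $N^{1+o(1)}$ arcs and steps, so it takes time $N^{1+o(1)}$. There are $O(\log N)$ phases. This proves Theorem 5. ∎

## 4. Proof of Theorem 4

Write $x(b)$ for the minimizer of $\frac12x^TMx-b^Tx$ over $x\ge0$. It is characterized by $x\ge0$ and $Mx\ge b$, with equality in the second condition on $\operatorname{supp}x$. We need its classical least-element property.

**Lemma 11.** If $y\ge0$ and $My\ge b$, then $x(b)\le y$.

*Proof.* Let $z=x(b)-y$. Wherever $z_v>0$ we have $x(b)_v>0$, and so $(Mz)_v\le0$. The off-diagonal entries of $M$ are nonpositive, so $0\ge z_+^TMz\ge z_+^TMz_+$. Since $M$ is positive definite, $z_+=0$. ∎

We will also use $M\mathbf 1=\kappa\ge d/U$.

**Lemma 12.** Suppose we are given $S_0$ with $\operatorname{vol}(S_0)\le N$, that $\|b_+\|_1\le N$, and that $b_v\le-d(v)$ outside $S_0$. If $U,1/\xi\le N^{O(1)}$, then in time $N^{1+o(1)}$ we can find $\tilde x$ with $0\le\tilde x\le x(b)\le\tilde x+\xi\mathbf 1$.

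*Proof.* Let $x=x(b)$. By Lemma 11, $x\le NU\mathbf 1$. Take supplies $\sigma=b_+$ and put $u=(-b)_+$. Define costs by $h_a(0)=0$ and
$$h_e'(z)=z/w_e,\qquad h_v'(z)=(z-u_v)_+/\kappa_v,$$
with both derivatives clipped to $[-NU,NU]$. These costs satisfy (2).

Consider the flow with $f^*_{ij}=w_{ij}(x_i-x_j)$ on edges and $f_v^*=\sigma_v-(Lx)_v$ on sink arcs. We have
$$f^*_v-u_v=\kappa_vx_v+(b-Mx)_v .$$
This equals $\kappa_vx_v$ if $x_v>0$, and is nonpositive if $x_v=0$. Therefore $h'_v(f_v^*)=x_v$ and $h_{ij}'(f^*_{ij})=x_i-x_j$.

So $\nabla H(f^*)$ is a vector of potential differences, with potential $0$ at the root, and it is orthogonal to every circulation. For any flow $f$,
$$H(f)-H(f^*)=\sum_a\big[h_a(f_a)-h_a(f_a^*)-h_a'(f_a^*)(f_a-f_a^*)\big]\ge\sum_{v}\frac{(h_v'(f_v)-x_v)^2}{2U}.$$
The inequality holds because every $h_a$ is convex and every $h'_v$ is $U$-Lipschitz.

Apply Theorem 5 with error at most $\xi^2/(8U)$. Then $|h_v'(f_v)-x_v|\le\xi/2$ for all $v$. Output $\tilde x_v=(h_v'(f_v)-\xi/2)_+$, which vanishes wherever $f_v=0$. ∎

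To prove Theorem 4, let $S^*=\operatorname{supp}x^*$. We maintain a vector $x$ and a number $\tau$ with
$$0\le x\le x^*,\qquad r:=b-Mx\le\tau d,$$
starting from $x=0$ and $\tau=U$. Each round halves $\tau$.

For $v\notin S^*$ we have $x_v=x_v^*=0$, and hence $r_v\le(b-Mx^*)_v\le0$. So the set $S_0=\{v:r_v>0\}$ lies inside $S^*$. The support of $x$ does too. We can therefore compute $S_0$, and all entries where $r\ne b$, in time $\tilde O(k)$.

Put $b'=(4/\tau)r-d$. Then $b'\le3d$ on $S_0$ and $b'\le-d$ elsewhere. Apply Lemma 12 to $b'$ with
$$N=3\operatorname{vol}(S_0)+U^\gamma+2,\qquad\xi=1/(2U),$$
and multiply its output by $\tau/4$. With $y=x(r-\tau d/4)$, we obtain $\tilde y$ such that
$$0\le\tilde y\le y\le\tilde y+\frac{\tau}{8U}\mathbf 1 .$$

Since $M(x^*-x)\ge r$, Lemma 11 gives $y\le x^*-x$. Thus $x+\tilde y\le x^*$. Since $M_{vv}\le2Ud(v)$,
$$r-M\tilde y=(r-My)+M(y-\tilde y)\le\tfrac\tau4d+\tfrac\tau4d .$$
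So the pair $(x+\tilde y,\tau/2)$ satisfies the invariant.

Finally, $M(x+\tau U\mathbf 1)\ge b$, so $x^*\le x+\tau U\mathbf 1$ by Lemma 11. Hence $O(\log(U/\zeta))$ rounds suffice. Each takes time $(k+U^\gamma)^{1+o(1)}$, and this bound absorbs the factor $\log U$. ∎

## 5. PageRank and clustering

Let $L$ be the unweighted Laplacian, $D=\operatorname{diag}(d)$ and $\beta=\alpha/(1-\alpha)$. The PageRank recurrence says that
$$\operatorname{pr}(r)=\beta D(L+\beta D)^{-1}r .$$
So the vector $p=\beta Dx$ has residual $r=\mathbf 1_s-(L+\beta D)x$.

If $x\ge0$ and $r\ge0$, then $Lx\le\mathbf 1_s$. Summing this over a level set $S=\{v:x_v\ge t\}$ gives
$$\sum_{uv\in E,\ u\in S,\ v\notin S}(x_u-x_v)\le1,\tag{9}$$
and every term of the sum is positive.

### Proof of Theorem 1

Only the component of $s$ matters, so assume that $G$ is connected. If $\alpha\ge\frac12$, use push [1]. Each push at $v$ moves at least $\varepsilon d(v)/2$ mass into $p$, so the pushes have total degree at most $2/\varepsilon$.

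Now assume $\beta\le1$. Put
$$\rho=\varepsilon/3,\qquad\beta'=\max\{\beta,\rho^2\},\qquad M=L+\beta'D,\qquad x^*=x(\mathbf 1_s-\rho d).$$
The vector $r^*=\mathbf 1_s-Mx^*$ equals $\rho d$ on $S^*=\operatorname{supp}x^*$, and lies between $0$ and $\rho d$ elsewhere. Its entries sum to $1-\beta'd^Tx^*\le1$. Hence $\operatorname{vol}(S^*)\le1/\rho$.

Apply Theorem 4 with $U=\rho^{-2}$, $\gamma=\frac12$ and $\zeta=\rho/2$. It returns a vector $\tilde x$ in time $\varepsilon^{-1-o(1)}$. The residual $\tilde r=\mathbf 1_s-M\tilde x$ satisfies $|\tilde r-r^*|\le\rho d$. Also $\tilde r_v\ge0$ outside $S^*$, because $\tilde x_v=0$ there. Thus $0\le\tilde r\le2\rho d$. If $\beta'=\beta$, output $p=\beta D\tilde x$.

Otherwise $\beta<\beta'=\rho^2$. Let $t=\min_v\tilde x_v$. This is $0$ unless the support of $\tilde x$ is all of $V$, which we can test by scanning the adjacency lists of the support.

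By (9), applied with $\beta'$, the vector $\tilde x$ changes by at most $1$ across any edge. Every vertex is within distance $|S^*|\le1/\rho$ of a minimizer of $\tilde x$. Therefore $0\le\tilde x_v-t\le1/\rho$ for all $v$.

Set $x=\tilde x+(\beta'/\beta-1)t\mathbf 1$, which has the same support as $\tilde x$. Then
$$\mathbf 1_s-(L+\beta D)x=\tilde r+(\beta'-\beta)D(\tilde x-t\mathbf 1).$$
The right side lies between $0$ and $3\rho d=\varepsilon d$. Output $p=\beta Dx$. ∎

### Proof of Corollary 2

This is a version of the sweep argument of [1]. Take $\beta=8\phi$ and $\varepsilon=1/(4k)$.

Let $z=(L+\beta D)^{-1}D\mathbf 1_C$. Since $\operatorname{pr}(d)=d$, we have $0\le z\le1/\beta$. Summing the equations for $z$ over $V\setminus C$ gives
$$\sum_{s\in C}d(s)\,\pi(s,V\setminus C)=\sum_{uv\in E,\ u\in C,\ v\notin C}(z_u-z_v)\le\frac{e(C)}\beta\le\frac{\operatorname{vol}(C)}8 .$$
By Markov's inequality, at least half of $C$ by volume has $\pi(s,C)\ge\frac34$. For such an $s$, Theorem 1 returns $p=\beta Dx$ with support volume at most $12k$. By (1), $\|p\|_1\ge\frac12$.

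Sort the support. Among the nonempty sets $S_t=\{v:x_v\ge t\}$ with $t>0$, output one that minimizes $e(S_t)/\operatorname{vol}(S_t)$. Call the minimum $\varphi\le1$, and assume $\varphi>0$.

By (9), along at least half of the edges leaving $S_t$, the value of $x$ drops by at most $2/(\varphi\operatorname{vol}(S_t))$. Lowering $t$ by this amount either makes it nonpositive or multiplies the volume by at least $1+\varphi/2$. Iterating,
$$t\le\frac2{\varphi\operatorname{vol}(S_t)}\sum_{i\ge0}(1+\varphi/2)^{-i}\le\frac6{\varphi^2\operatorname{vol}(S_t)}.$$
Consequently
$$\frac12\le\beta\sum_vd(v)x_v\le\frac{6\beta}{\varphi^2}\sum_{v:\,x_v>0}\frac{d(v)}{\operatorname{vol}(S_{x_v})}\le\frac{6\beta}{\varphi^2}(1+\ln12k).$$
So $\varphi^2\le96\phi(1+\ln12k)$. ∎

## 6. Proof of Theorem 3

We use reversibility: $d(u)\pi(u,v)=d(v)\pi(v,u)$.

### Upper bounds

For a single source, standard Monte Carlo estimation uses $O(1/\delta)$ walks, each of expected length $O(1/\alpha)$.

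For a single target, run Theorem 1 from $t$ with $\varepsilon=c\delta/(2\Delta)$. By (1) and reversibility, $d(t)p(v)/d(v)$ is within $c\delta/2$ of $\pi(v,t)$ for every $v$.

Both algorithms also solve the single-pair problem. The remaining term $\sqrt{\Delta/(\alpha\delta)}$ matters only when $\alpha\Delta/\delta\ge1$. In that case run Theorem 1 from $s$ with $\varepsilon=\sqrt{\alpha\delta/\Delta}$, and use the estimator of [14]:
$$\pi(s,t)=p(t)+\mathbb E_{v\sim\pi(t,\cdot)}\big[d(t)r(v)/d(v)\big].$$
Each sample lies in $[0,\varepsilon\Delta]$ and has variance at most $\varepsilon\Delta\,\pi(s,t)$. By Chebyshev's inequality, $O(\varepsilon\Delta/\delta)$ walks suffice. The expected total time is
$$\varepsilon^{-1-o(1)}+\tilde O\big(\varepsilon\Delta/(\alpha\delta)\big)=\big(\Delta/(\alpha\delta)\big)^{1/2+o(1)}.$$

### Lower bounds

We use the swap instances of [3], and analyze them uniformly in $\alpha$.

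Let $G$ have two *sides*. Side $i$ is a complete bipartite graph with parts $A_i$ and $B_i$, where $|A_i|=x\ge2$ and $|B_i|=y\ge2$. Put $q=xy$. Fix $s\in A_1$ and $t\in A_2$, so that $d(t)=y$.

A *swap* replaces edges $a_1b_1$ and $a_2b_2$, one from each side, by $a_1b_2$ and $a_2b_1$, in the same adjacency-list positions. There are $q^2$ swaps. In $G$ we have $\pi(s,t)=0$. We claim that after any swap,
$$\pi(s,t)\ge\frac{y}{128\,q\,(1+256\alpha q)}.\tag{10}$$

Let $Q$ be the transition matrix of the simple random walk in the swapped graph. Call a vertex *regular* if the swap does not touch it. From any vertex, one step reaches a regular vertex in the opposite part of the same side with probability at least $\frac12$. A regular vertex steps to any given $v$ in its opposite part with probability $d(v)/q$. So for $u,v$ on the same side,
$$Q^j(u,v)\ge d(v)/(4q)\quad\text{for some }j\in\{2,3\}.\tag{11}$$
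For all $w$ and $j$ we have $\pi(w,\cdot)\ge(1-\alpha)^j\pi(w,\cdot)Q^j$. Averaging over $j=2,3$ gives
$$\pi(w,v)\ge\frac{d(v)}{64q}\,\pi(w,\text{side of }v).\tag{12}$$

If $\pi(t,\text{side }1)\ge\frac12$, then (12) and reversibility give $\pi(s,t)\ge y/(128q)$, which implies (10). Otherwise they give $\pi(u,t)\ge y/(128q)$ for every $u$ on side 2.

In this second case, split the walk from $s$ into blocks of four steps. By (11) with $v=a_1$, a block starting on side 1 reaches side 2 with probability at least $1/(64q)$. It stops with probability at most $4\alpha$. So the walk reaches side 2 before stopping with probability at least $1/(1+256\alpha q)$. The Markov property now gives (10).

**Single pair.** Here $Y\ge2$. Take $y=\min\{\Delta,\lfloor Y\rfloor\}$ and $x=\lceil Y/y\rceil+1$, so that $Y\le q\le3Y$. By the definition of $Y$, both $\delta Y$ and $\alpha\delta Y^2$ are at most $\min\{\Delta,Y\}\le2y$. So (10) gives $\pi(s,t)\ge10^{-6}\delta>2c\delta$.

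A correct algorithm must therefore distinguish $G$ from each swapped graph. Couple its random choices on the two graphs. For each swap, with probability at least $1-2p_f$, the run on $G$ makes a query whose answer that swap changes.

Any one query is changed by at most $q$ of the $q^2$ swaps. This includes ADJ queries. It also includes NEIGH-SORTED queries, because all neighbors of a vertex have the same degree. Degree and JUMP queries are unaffected. So the expected number of queries on $G$ is at least $(1-2p_f)q=\Omega(Y)$.

**Single source.** Apply the single-pair bound with $\Delta\ge1/(\alpha\delta)$.

**Single target.** Replace side 1 by a single edge $a_1b_1$. On side 2 take $y=\Delta$ and $x=\lceil2/\delta\rceil$.

After a swap, both vertices of side 1 step directly to side 2. So $\pi(a_1,\text{side }2)\ge(1-\alpha)\pi(a_1,\text{side }1)$, and hence $\pi(a_1,\text{side }2)\ge\frac13$. Inequality (12) still holds for $v$ on side 2, and gives $\pi(a_1,t)\ge1/(192x)>2c\delta$. In $G$ this value is $0$.

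On $G$, the algorithm sees only side 2, and each of its queries is changed by at most one of the $q$ swaps. It therefore needs $\Omega(q)=\Omega(\Delta/\delta)$ queries in expectation. ∎

With $\Delta=2$, the last bound shows that guarantee (1) requires time $\Omega(1/\varepsilon)$ for every $\alpha\le\frac12$. So Theorem 1 is optimal up to the $o(1)$, even among randomized algorithms.

## 7. Exact local flows

**Corollary 13.** Suppose each edge has, in each direction, an integer capacity and an integer cost in $[0,U]$. Let $\sigma\ge0$ be integer supplies on a given set $S_0$. Each vertex can absorb an integer amount $u_v\ge0$, with $u_v\ge\theta d(v)$ outside $S_0$, where $1\le\theta\le U$. Let $N\ge\operatorname{vol}(S_0)+\|\sigma\|_1/\theta$ and $U\le N^{O(1)}$. Then a minimum-cost maximum flow and a minimum cut can be found deterministically in time $N^{1+o(1)}$.

*Proof.* Call a vertex *full* if it absorbs $u_v$. In any feasible flow, the full vertices have volume at most $N$. A flow that is not maximum thus has an augmenting path with at most $N$ edges, obtained by stopping at the first vertex that is not full.

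Put $B=NU+1$. The minimum-cost maximum flows are then exactly the minimizers of
$$\text{cost}+B\cdot(\text{unrouted supply}).$$
For a subgraph $G'$ containing $S_0$, let $\operatorname{val}(G')$ be the minimum of this objective in $G'$. It is an integer, by integrality of minimum-cost flow.

Define convex costs that charge the ordinary edge costs, plus $B$ per unit by which an edge capacity or absorption limit is exceeded. On any $G'$, their optimum equals $\operatorname{val}(G')$. In one direction, put unrouted supply on its own sink arc. In the other, take an optimal path flow as in Lemma 7, and cancel paths through violated constraints until none remain. Each cancelled unit saves at least $B$ and becomes one unit of unrouted supply.

Measure flow in units of $\theta$ and apply Theorem 5. The support of its output, together with $S_0$, is a subgraph $G'$ of size $N^{1+o(1)}$ with $\operatorname{val}(G')<\operatorname{val}(G)+1$. The two values are therefore equal.

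Solve the problem on $G'$ with the algorithm of [4], after capping each $u_v$ at $\|\sigma\|_1$. That algorithm deterministically computes an exact minimum-cost flow on $n$ arcs with polynomially bounded integer data in time $n^{1+o(1)}$.

The vertices reachable from unrouted supply in the residual graph of $G$ form a minimum cut. They are all full, so a search finds them in time $\tilde O(N)$. ∎

For example, suppose $s$ lies in a set of volume less than $\nu$ with at most $j$ outgoing edges, where $j\ge1$. Give each edge capacity $\nu$, set $u=d$, and put supply $(j+1)\nu$ at $s$. The minimum cut is then a set $S\ni s$ with
$$\nu\,e(S)+\operatorname{vol}(S)<(j+1)\nu .$$
So $e(S)\le j$ and $\operatorname{vol}(S)=O(j\nu)$. We find it deterministically in time $(j\nu)^{1+o(1)}$, compared with the randomized $O(j^2\nu)$ bound of [9].

## References

1. R. Andersen, F. Chung, K. Lang. Local graph partitioning using PageRank vectors. FOCS 2006.
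2. R. Andersen, Y. Peres. Finding sparse cuts locally using evolving sets. STOC 2009.
3. C. Bertram, M. V. Jensen. Personalized PageRank estimation in undirected graphs. arXiv, 2026.
4. J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
5. J. van den Brand, Y. P. Liu, A. Sidford. Dynamic maxflow via dynamic interior point methods. STOC 2023.
6. L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, s-t shortest path, and minimum-cost flow. STOC 2024; arXiv:2311.18295.
7. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
8. L. Chen, R. Peng, D. Wang. 2-norm flow diffusion in near-linear time. FOCS 2021.
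9. S. Forster, D. Nanongkai, T. Saranurak, L. Yang, S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
10. K. Fountoulakis, F. Roosta-Khorasani, J. Shun, X. Cheng, M. Mahoney. Variational perspective on local graph clustering. Mathematical Programming, 2019.
11. K. Fountoulakis, D. Wang, S. Yang. p-norm flow diffusion for local graph clustering. ICML 2020.
12. K. Fountoulakis, S. Yang. Open problem: running time complexity of accelerated ℓ1-regularized PageRank. COLT 2022.
13. D. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. JACM, 1990.
14. P. Lofgren, S. Banerjee, A. Goel. Bidirectional PageRank estimation: from average-case to worst-case. WAW 2015.
15. D. Martínez-Rubio, E. Wirth, S. Pokutta. Accelerated and sparse algorithms for approximate personalized PageRank and beyond. COLT 2023.
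16. L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
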